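\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{remark}{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\II}{\mathbb{I}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[The Burgers fixed point for $1<d<2$]{The fixed point of the stochastic Burgers equation \\ between dimensions one and two}
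\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the stationary stochastic Burgers equation
$$
\partial_t u=\delta\partial_x^2u-Bu+\partial_xu^2+\sqrt{2(B-\delta\partial_x^2)}\,\xi
$$
on the product of the real line and a hierarchical lattice with Laplacian $-B$. The spectral dimension $d$ of this space can be any number in $(1,2)$. We prove that for every $\delta>0$ the solution converges at large scales to a non-Gaussian Markov process, with the dynamical exponent $z=6/(5-d)$ predicted by Janssen and Schmittmann. The limit depends neither on $\delta$ nor on the short range couplings, and it is also the inviscid limit of the corresponding continuum equation. This gives a continuum of universality classes between the KPZ class and the Gaussian one. The proof uses no exact formula and no small parameter. It rests on a quantity which is monotone along the renormalization flow and whose increments control those of all correlations.
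\end{abstract}

\maketitle

Following van Beijeren, Kutner and Spohn~\cite{BKS}, the fluctuations of a conserved density driven along one direction of $\RR^d$ are described by the stochastic Burgers equation
\begin{equation}
\label{eq:sbe}
\partial_tu=\delta\partial_x^2u+\Delta_\perp u+\partial_xu^2+\sqrt{-2(\delta\partial_x^2+\Delta_\perp)}\,\xi .
\end{equation}
Here $x$ is the coordinate along the drive, $\Delta_\perp$ is the Laplacian in the other $d-1$ directions and $\xi$ is a space-time white noise. The spatial white noise is formally invariant. Janssen and Schmittmann~\cite{JS} predicted that for every real $d<2$ the large scales of~\eqref{eq:sbe} are governed by a non-Gaussian fixed point of the renormalization group, at which correlations spread along the drive like $t^{1/z}$ with
\begin{equation}
\label{eq:z}
z=\frac{6}{5-d}.
\end{equation}
This is the exponent for which the white noise, the transverse diffusion and the nonlinearity are all scale invariant. The viscosity $\delta$ flows to zero, so the fixed point is formally an inviscid equation.

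Integer dimensions are by now well understood. For $d\ge3$ the large scale fluctuations are Gaussian~\cite{CGT}. For $d=2$ they are Gaussian after a logarithmic correction~\cite{CMT,CKM}, whose exponent was first obtained by Yau~\cite{Yau} for the exclusion process. For $d=1$ one has $z=3/2$~\cite{BQS}, and the limit is the KPZ fixed point~\cite{MQR,QS,Vir}; see~\cite{Gen} for a recent study of its generator. The construction of this limit in~\cite{MQR} relies on exact formulas, and none is known once there is a transverse direction. To our knowledge the fixed point has not been constructed for any $d\in(1,2)$.

The natural framework for such equations is that of the controlled, or energy, solutions of Gon\c{c}alves and Jara~\cite{GoJ} and Gubinelli and Jara~\cite{GJ}, in which the linear part of the dynamics regularizes the drift. As pointed out in~\cite{GJ}, the estimates which give existence do not control the difference between two approximations. Uniqueness was later proved for subcritical and some critical equations~\cite{GP18,GP20,GPP}, where the linear part is at least as strong as the drift at small scales. At the fixed point of Janssen and Schmittmann the linear part does not regularize in $x$ at all, and these methods do not apply.

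In this paper we construct the fixed point for every $d\in(1,2)$ and we prove that it is universal. As is customary since Dyson~\cite{Dys,BS}, non-integer dimensions are realized by a hierarchical Laplacian, which we use only in the transverse direction (for a hierarchical singular SPDE in another context see~\cite{FG}). Consider infinitely many Burgers equations $u^0,u^1,\dots$ on the line, called lanes, coupled by
\begin{equation}
\label{eq:array}
\partial_tu^i=\delta\partial_x^2u^i-(Bu)^i+\partial_x(u^i)^2+\Big(\sqrt{2(B-\delta\partial_x^2)}\,\xi\Big)^i,\qquad B=\sum_{j\ge1}r_j(1-E_j),
\end{equation}
where $E_j$ averages over dyadic blocks of $2^j$ lanes. We assume that $r_j>0$ and $b^jr_j\to1$ for some $b>4$. The walk generated by $-B$ has return probability of order $t^{-(d-1)/2}$, where
$$
d=1+\frac{2\log2}{\log b}\in(1,2).
$$
Let $z$ be given by~\eqref{eq:z}. We rescale time by $b^n$, the coordinate $x$ by $b^{n/z}$ and the lane index by $2^n$. Our main result, Theorem~\ref{th:array}, says that for every $\delta>0$ and all such rates the stationary solution of~\eqref{eq:array} converges to a Markov process $u^*$ which depends only on $b$. Theorem~\ref{th:inviscid} constructs $u^*$ as the inviscid limit of a continuum equation and shows that it is self-similar and not Gaussian. Theorem~\ref{th:diff} shows that the bulk diffusivity of~\eqref{eq:array} is of exact order $t^{(2-d)/3}$, in the sense of Laplace transforms.

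The proof has three ingredients. The first is a sign. Write $u=\partial_xh$. The derivative of a correlation with respect to $\delta$ is the scalar product of the $h$-gradients of a forward and a backward solution of the Kolmogorov equation. By the maximum principle these gradients are nonnegative for increasing observables. Hence the variance $V$ of a height increment increases with $\delta$, and its increments dominate those of all correlations. This already gives the inviscid limit. The second ingredient is convexity: the forward solution is convex in $h$ and the backward one is concave, which makes $V$ decreasing in the rates $r_j$. The two monotonicities show that \emph{lowering} the rates at the scale of the lattice has no effect on the limit. The third ingredient is analytic continuation, which shows that \emph{raising} them has no effect either. At infinite rates the continuum equation becomes the lattice one.

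Several tools are borrowed. Quastel and Sarkar~\cite{QS} compare two dynamics with a common invariant measure through their Dirichlet forms. The truncation of the resolvent equation in the chaos degree goes back to~\cite{LQSY}, and our construction of the generator at fixed viscosity is a variant of~\cite{GP20,GPP}. Lemma~\ref{lem:hu} is a conditional form of a correlation inequality of Hu~\cite{Hu}.

\bigskip
\textbf{Plan.} In Sec.~\ref{sec:gen} we construct the dynamics at fixed viscosity. Sec.~\ref{sec:height} introduces $V$, and Sec.~\ref{sec:mono} proves its monotonicity. In Sec.~\ref{sec:est} we deduce estimates which are uniform in the viscosity. The fixed point is constructed in Sec.~\ref{sec:inviscid}, the convergence of~\eqref{eq:array} is proved in Sec.~\ref{sec:array}, and Sec.~\ref{sec:diff} treats the diffusivity.

\bigskip
\textbf{Notations.} Let $Y$ be the group of sequences $y=(y_j)_{j\in\ZZ}$ in $\ZZ/2\ZZ$ which vanish for large $j$. Let $Y_j=\{y:y_i=0\text{ for }i\ge j\}$, with $Y_{-\infty}=\{0\}$ and $Y_\infty=Y$. The Haar measure gives mass $2^j$ to $Y_j$, and $E_j$ is the average over cosets of $Y_j$. The map $y\mapsto\sum_jy_j2^j$ sends these cosets to dyadic intervals of $[0,\infty)$, and we write $2y$ for the corresponding shift of $y$.

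Points of $X=\RR\times Y$ are denoted by $\zeta=(x,y)$, and $\mu$ is the law of the white noise $u$ on $X$. For $F\in L^2(\mu)$ we write $F_n$ for the component in the $n$-th chaos and $F_{\le n}=F_0+\dots+F_n$. The number operator is $\cN$, the Malliavin derivative is $D_\zeta$, and
$$
\nabla_\zeta F=-\partial_xD_\zeta F
$$
is the derivative with respect to the height $h(\zeta)$. For $\sigma\in Y$, $F^\sigma$ is the translate of $F$ by $\sigma$. All $L^2$ norms are written $\|\cdot\|$ and all bilinear $L^2$ pairings $\la\cdot,\cdot\ra$.

Let $\cD$ be the span of the functions $\psi(x)\II_{\sigma+Y_j}(y)$ with $\psi\in C_c^\infty(\RR)$. Let $\cC$ be the dense subspace of $L^2(\mu)$ made of the functions $\hat f(u(\psi_1),\dots,u(\psi_N))$, with $\psi_i\in\cD$ and $\hat f$ smooth with bounded gradient. For each $f\in\cC$ there are $0\le\varphi\in C_c^\infty(\RR)$ and $k\ge0$ such that $|\nabla_\zeta f|\le\varphi(x)\II_{Y_k}(y)$. We then say that $f$ is \emph{dominated by} $(\varphi,k)$.

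\section{The generator}
\label{sec:gen}

\begin{definition}[Model]
A model $M=(\delta,a,m,r)$ consists of a viscosity $\delta>0$, two levels $-\infty\le a\le0\le m\le\infty$ and rates $r_j>0$ for $a<j\le m$, such that
$$
\sum_{j>0}r_j<\infty,\qquad\sum_{j\le0}2^{-j}r_j^{-1/2}<\infty .
$$
It is \emph{finite} if $a$ and $m$ are finite. Its equation, on $\RR\times Y_m/Y_a$, is
\begin{equation}
\label{eq:model}
\partial_tu=-\Omega u+\partial_xu^2+\sqrt{2\Omega}\,\xi,\qquad\Omega=B-\delta\partial_x^2,\qquad B=\sum_{a<j\le m}r_j(1-E_j).
\end{equation}
\end{definition}

The lanes are the cosets of $Y_a$, and~\eqref{eq:array} is the case $a=0$, $m=\infty$. For $a=-\infty$ and $r_j=b^{-j}$ the second summability condition is exactly $b>4$, that is $d<2$. In this section finite models are also allowed to have $B=0$.

Let $L^2(M)\subset L^2(\mu)$ consist of the functions of $E_au$ restricted to $\RR\times Y_m$. Operators on $L^2(M)$ are extended to $L^2(\mu)$ by first taking the conditional expectation. Integrals in $y$ run over $Y_m$. Define
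$$
\cE(G,F)=\delta\la\nabla G,\nabla F\ra+\la DG,BDF\ra,\qquad
\cG(G,F)=\int\EE\big[D_\zeta^2G\,\nabla_\zeta F-\nabla_\zeta G\,D_\zeta^2F\big]\dd\zeta ,
$$
where $D^2_\zeta=D_\zeta D_\zeta$. The drift acts on polynomials as $\int{:}u(\zeta)^2{:}\,\nabla_\zeta F\,\dd\zeta$. Gaussian integration by parts shows that the generator $L$ of~\eqref{eq:model} satisfies $\la G,LF\ra=-\cE(G,F)+\cG(G,F)$. The form $\cG$ is antisymmetric and only couples chaoses whose degrees differ by one.

Let $\cH^1\subset L^2(M)$ be the space with norm $\|F\|_1^2=\|F\|^2+\cE(\bar F,F)$, let $\cH^{-1}$ be its dual, and let $\cH^1_{\rm fin}$ be the subspace of finite chaos expansions. Put
$$
K=\delta^{-1/2}\Big(1+\sum_j2^{-j}(1+r_j)^{-1/2}\Big)<\infty .
$$

\begin{lemma}
\label{lem:trace}
For $F,G\in\cH^1$ we have $\int\|D_\zeta^2F_n\|^2\dd\zeta\le Kn^{3/2}\|F_n\|_1^2$. In particular
$$
|\cG(G_{n+1},F_n)|\le(K/\delta)^{1/2}(n+1)^{3/4}\|G_{n+1}\|_1\|F_n\|_1 .
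$$
\end{lemma}

\begin{proof}
We use the Fourier transform on $\RR\times Y_m/Y_a$. The range of $E_{j-1}-E_j$ has Plancherel mass $2^{-j}$, and $B\ge r_j$ on it. The constants have mass $2^{-m}\le1$. Therefore $\int(\eps+\Omega(\eta))^{-1}\dd\eta\le K\eps^{-1/2}$ for $\eps\le1$. Let $f$ be the symmetric kernel of $F_n$ and $f^\Delta$ its restriction to $\zeta_1=\zeta_2$. This restriction is a convolution integral in Fourier variables, so Cauchy--Schwarz gives
\begin{equation}
\label{eq:trace}
\|f^\Delta\|^2\le\la\bar f,(\eps+\Omega_1)f\ra\int\frac{\dd\eta}{\eps+\Omega(\eta)},
\end{equation}
where $\Omega_1$ acts on the first variable. Now $\|F_n\|^2=n!\|f\|^2$, $\cE(\bar F_n,F_n)=n\,n!\la\bar f,\Omega_1f\ra$ and $\int\|D_\zeta^2F_n\|^2\dd\zeta=n(n-1)n!\|f^\Delta\|^2$. Take $\eps=1/n$.
\end{proof}

In the next lemma we allow any subset of the rates to be multiplied by a complex number $\kappa$ with $\Re\kappa>0$. The space $\cH^1$ is left unchanged.

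\begin{lemma}
\label{lem:res}
For $\lambda>0$ and $\rho\in\cH^{-1}$ there is a unique $F=R_\lambda\rho\in\cH^1$ such that
\begin{equation}
\label{eq:weak}
\lambda\la\chi,F\ra+\cE(\chi,F)-\cG(\chi,F)=\rho(\chi)\qquad\text{for all }\chi\in\cH^1_{\rm fin}.
\end{equation}
It satisfies
\begin{equation}
\label{eq:energy}
\lambda\|F\|^2+\Re\cE(\bar F,F)=\Re\rho(\bar F).
\end{equation}
The transpose $R_\lambda^\dagger$ is obtained by changing the sign of $\cG$, or equivalently by conjugating with $u\mapsto-u$. Let $M'$ be another model with the same space $\cH^1$. For $f,g\in L^2(M)$ put $F=\lambda R_\lambda f$, $F'=\lambda R'_\lambda f$ and $G'=\lambda(R'_\lambda)^\dagger g$. Then
\begin{equation}
\label{eq:diff}
\lambda\la g,F-F'\ra=(\cE'-\cE)(G',F).
\end{equation}
\end{lemma}

\begin{proof}
On the chaoses of degree at most $n$ the equation is solved by the Lax--Milgram theorem, since $\Re\cG(\bar F,F)=0$ there. These solutions are bounded in $\cH^1$, and any weak limit solves~\eqref{eq:weak}.

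For $F,G\in\cH^1$,
$$
\cG(G_{\le n},F)-\cG(G,F_{\le n})=\cG(G_n,F_{n+1})-\cG(G_{n+1},F_n).
$$
By Lemma~\ref{lem:trace} this is at most $(n+1)^{3/4}$ times a summable sequence, so it tends to zero along a subsequence. For $G=\bar F$ the left side is $2\Re\cG(\bar F_{\le n},F)$. Testing~\eqref{eq:weak} with $\bar F_{\le n}$ thus gives~\eqref{eq:energy}, and uniqueness follows.

Let $G'$ solve the equation of $M'$ with $-\cG$ in place of $\cG$ and with source $\lambda g$. Test it with $F_{\le n}$, test the equation for $F$ with $G'_{\le n}$, and subtract. In the limit $\lambda\la G',f\ra-\lambda\la g,F\ra=(\cE-\cE')(G',F)$. The case $M'=M$ identifies the transpose, and then the general case is~\eqref{eq:diff}.
\end{proof}

For real rates the operators $\lambda R_\lambda$ are contractions of $L^2(M)$, and $R_\lambda$ satisfies the resolvent identity. For $f\in\cH^1_{\rm fin}$ we have $Lf\in\cH^{-1}$, so $\|\lambda R_\lambda f-f\|=\|R_\lambda Lf\|=O(\lambda^{-1/2})$. Hence $R_\lambda$ is the resolvent of a strongly continuous contraction semigroup $P_t$. We will see that $P_t$ is Markov and preserves $\mu$. By the \emph{stationary solution} of~\eqref{eq:model} we mean the associated Markov process started from $\mu$.

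For a single lane and $B=0$, $P_t$ is the transition semigroup of the stationary energy solution on $\RR$ (see \cite[Sec.~5.3]{GP20} and~\cite{GPP}), and this solution is the Cole--Hopf one by~\cite[Thm.~2.4]{GP18}. For finitely many lanes and $B=0$, $P_t$ is the product of these semigroups. Indeed, tensor products of functions in the one-lane domain solve~\eqref{eq:weak} and span a core for the product.

\begin{lemma}
\label{lem:volume}
Let $a>-\infty$, $m=\infty$ and $f\in\cC\cap L^2(M)$. Let $F^{m'}=\lambda R_\lambda f$ be computed in the model truncated at the upper level $m'$. Then $F^{m'}$ converges weakly in $L^2(\mu)$, as $m'\to\infty$, to $\lambda R_\lambda f$ computed in $M$.
\end{lemma}

\begin{proof}
Fix $k$ and keep only the levels $j\le k$ in the norm $\|\cdot\|_1$. Lemma~\ref{lem:trace} holds for this norm, and $F^{m'}$ is bounded in it by~\eqref{eq:energy}, uniformly in $k$ and $m'\ge k$. So every weak limit point lies in $\cH^1$. Let $\chi\in\cH^1_{\rm fin}$ have kernels with compact support in $y$. The levels $j>k$ contribute at most $C_\chi\sum_{j>k}r_j$ to $\cE(\chi,F^{m'})$, and all other terms of~\eqref{eq:weak} pass to the limit. Such $\chi$ are dense in each chaos of $\cH^1$, so we conclude by uniqueness.
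\end{proof}

From now on $\lambda\ge1$.

\section{The height functional}
\label{sec:height}

Let first $m<\infty$. For a real $\varphi\in L^2(\RR)$ consider
$$
\ell=\int\varphi(x)h(x,y)\,\dd\zeta .
$$
If $\varphi=-\psi'$ with $\psi\in H^1(\RR)$, then $\ell=u(\psi\otimes1)\in\cH^1_{\rm fin}$. In general $\ell$ is not a function of $u$, but the rules $\nabla\ell=\varphi$, $BD\ell=0$ and $D^2\ell=0$ give a meaning to $\cE(\ell,\ell)$ and to
$$
L\ell=-\cE(\cdot,\ell)+\cG(\cdot,\ell)\in\cH^{-1}.
$$
By Lemma~\ref{lem:trace}, the squared norm of $L\ell$ is at most $C(\delta+K)2^m\|\varphi\|^2$. We define
$$
W=R_\lambda L\ell,\qquad W^\dagger(u)=-W(-u),\qquad V=2^{-m}\big(\cE(\ell,\ell+W)-\cG(\ell,W)\big).
$$
These objects are continuous in $\varphi\in L^2(\RR)$. On the dense set $\varphi=-\psi'$ we have
\begin{equation}
\label{eq:Vlin}
\ell+W=\lambda R_\lambda\ell,\qquad\ell+W^\dagger=\lambda R_\lambda^\dagger\ell,\qquad V=2^{-m}\lambda\la\ell,\ell-\lambda R_\lambda\ell\ra,
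\end{equation}
where the last identity follows by testing the equation for $W$ with $\ell$. So $V$ is a Laplace transform of the variance of the increment of $\ell$, per unit of transverse volume. By continuity, \eqref{eq:energy} and~\eqref{eq:diff} give for all $\varphi$
\begin{align}
\label{eq:V1}
\Re V&=2^{-m}\big(\lambda\|W\|^2+\Re\cE(\ell+\bar W,\ell+W)\big),\\
\label{eq:V2}
V'-V&=2^{-m}(\cE'-\cE)(\ell+W'^\dagger,\ell+W).
\end{align}
In particular, for real rates and uniformly in $\lambda\ge1$,
\begin{equation}
\label{eq:V3}
0\le V\le C(\delta+K)\|\varphi\|^2 .
\end{equation}
For $m=\infty$ we define $V$ as the limit of its values in the truncated models, along a free ultrafilter which is fixed once and for all. This preserves~\eqref{eq:V3} and all the inequalities below.

\begin{lemma}
\label{lem:compare}
Let $M$ be a model, $f\in L^2(M)$ and $F=\lambda R_\lambda f$.
\begin{itemize}
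\item[i)] If $M'$ differs from $M$ only by rates with $(1+\eta)^{-1}\le r_j'/r_j\le1+\eta$, then $\|F-F'\|\le\eta\|f\|$ and $V'\le(1+\eta)^2V$.
\item[ii)] If a subset of the rates is multiplied by $\kappa$, then $V$ is holomorphic in $\{\Re\kappa>0\}$ and $\Re V\ge0$.
\item[iii)] Let $M^c$ be obtained by raising the lower level from $a$ to $a'\le0$, and put
$$
\eps^2=\delta^{-3/2}\sum_{a<j\le a'}2^{-j}r_j^{-1/2}.
$$
Then $|\sqrt V-\sqrt{V^c}|\le\eps\sqrt{V^c}$. If $f\in L^2(M^c)$, then $\|F-F^c\|\le\eps\|f\|$.
\end{itemize}
\end{lemma}

\begin{proof}
For $V$ it suffices to treat $m<\infty$. In the case of ii) this is because holomorphic functions with nonnegative real part, bounded at $\kappa=1$, form a normal family.

i) We have $|r_j'-r_j|\le\eta\sqrt{r_jr_j'}$. Cauchy--Schwarz in~\eqref{eq:diff}, together with $\cE(F,F)\le\lambda\|f\|^2$, gives the first bound. In~\eqref{eq:V2}, together with~\eqref{eq:V1}, it gives $|V'-V|\le\eta\sqrt{VV'}$, which implies the second.

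ii) The difference of the functions $W$ for two values of $\kappa$ solves~\eqref{eq:weak} with a source proportional to the difference of these values. So $W$ is continuous in $\kappa$, and~\eqref{eq:V2} shows that $V$ is complex differentiable. The sign follows from~\eqref{eq:V1}.

iii) Let $\mathsf E$ be the conditional expectation onto $L^2(M^c)$. Write $D=D^c+D^f$ with $D^c=E_{a'}D$. The fields $\nabla F^c$ and $D^2_\zeta F^c$ are invariant under $\mathsf E$ and constant on the cosets of $Y_{a'}$, while $D^f$ has mean zero on these cosets. Hence $\cE(\chi,F^c)=\cE^c(\mathsf E\chi,F^c)$ and
$$
\cG(\chi,F^c)=\cG^c(\mathsf E\chi,F^c)+\rho(\chi),\qquad\rho(\chi)=\int\la\mathsf E(D_\zeta^f)^2\chi,\nabla_\zeta F^c\ra\,\dd\zeta .
$$
So $F-F^c=R_\lambda\rho$. Only the part of $\chi$ of degree exactly two in the variables $(1-E_{a'})u$ contributes to $\rho$. Apply~\eqref{eq:trace} to these two variables, with $\eps=0$ there and with $\eta$ restricted to the levels $j\le a'$. This gives
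$$
\int\|\mathsf E(D_\zeta^f)^2\chi\|^2\dd\zeta\le\delta^{-1/2}\sum_{a<j\le a'}2^{-j}r_j^{-1/2}\,\cE(\chi,\chi).
$$
Since $\delta\|\nabla F^c\|^2\le\cE(F^c,F^c)$, we get from~\eqref{eq:energy}
$$
\lambda\|F-F^c\|^2+\cE(F-F^c,F-F^c)\le\eps^2\cE(F^c,F^c).
$$
This proves the bound on $F$. The same computation applies to $\ell+W$ and $\ell+W^c$. By~\eqref{eq:V1} and the triangle inequality it gives the bound on $V$.
\end{proof}

\section{Monotonicity}
\label{sec:mono}

Throughout this section $0\le\varphi\in C_c^\infty(\RR)$ and the rates are real. We call $A\in L^2(M)$ \emph{convex} if $A(u+v)+A(u-v)\ge2A(u)$ almost surely, for every $v\in\cD$. Convex functions form a closed convex cone, which is therefore weakly closed.

\begin{lemma}[Maximum principle]
\label{lem:order}
Let $M$ be finite. Then $\lambda R_\lambda$ is a Markov operator preserving $\mu$. The function $W$ is convex and invariant under translations in $y$. If $f\in\cC\cap L^2(M)$ is dominated by $(\varphi,k)$ with $k\le m$, then $F=\lambda R_\lambda f$ satisfies almost everywhere
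\begin{equation}
\label{eq:dom}
\sum_{\sigma\in Y_m/Y_k}|\nabla_\zeta F^\sigma|\le\varphi(x)+\nabla_\zeta W,\qquad\int|\nabla_\zeta F|\,\dd x\le\|\varphi\|_{L^1}\,q(y),
\end{equation}
where $q=\lambda(\lambda+B)^{-1}\II_{Y_k}$. In particular $\varphi+\nabla W\ge0$.
\end{lemma}

\begin{proof}
We approximate the dynamics by a splitting scheme with parameter $\tau>0$. Let the heights of the lanes evolve by independent Cole--Hopf flows
$$
h\mapsto\delta\log\int Z(t,x;s,x')e^{h(x')/\delta}\dd x',
$$
where $Z>0$ is the Green function of the stochastic heat equation~\cite{AJRS}. At the times of a Poisson process $N_t$ of rate $1/\tau$, replace $h$ by
$$
e^{-\tau B}h+(1-e^{-2\tau B})^{1/2}\tilde h,
$$
where $\partial_x\tilde h$ is a fresh white noise. The matrix $e^{-\tau B}$ is stochastic. Hence, for every realization of the noises, $h_0\mapsto h_t(\zeta)$ is increasing and convex, and adding a function $c(y)$ to $h_0$ adds $e^{-\tau N_tB}c$ to $h_t$.

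The process $u=\partial_xh$ is Markov and preserves $\mu$. Let $\cB$ be the second quantization of $B$, so that $\la DG,BDF\ra=\la G,\cB F\ra$. The generator of $u$ is that of the model with $B=0$, plus the bounded operator $-\tau^{-1}(1-e^{-\tau\cB})$. Its resolvent $R^\tau_\lambda$ therefore solves~\eqref{eq:weak} and~\eqref{eq:energy} with $\cB$ replaced by $\tau^{-1}(1-e^{-\tau\cB})$. These operators increase to $\cB$ as $\tau\downarrow0$. By weak compactness and uniqueness, $R_\lambda^\tau\rho\to R_\lambda\rho$ weakly in $L^2$, together with the gradient $\nabla$, both for $\rho\in L^2(M)$ and for $\rho=L\ell$. All the assertions are stable under this convergence, so it is enough to prove them for the scheme.

Let $T$ be an independent exponential time of parameter $\lambda$. Then $F^\tau=\lambda R_\lambda^\tau f=\EE[f(u_T)\,|\,u_0]$. We need the analogous formula for $W^\tau=R^\tau_\lambda L\ell$. Put
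$$
w(x)=\EE\Big[\int(h_T-h_0)(x,y)\,\dd y\,\Big|\,u_0\Big].
$$
The jumps do not change $\int h\,\dd y$, and the time increments of the stationary KPZ height have finite second moments. So $w$ is a square integrable, stationary and ergodic field. The function $\varphi^\eps=\varphi-\eps\varphi(\eps\,\cdot)$ has mean zero, so for it~\eqref{eq:Vlin} gives $W^\tau=\int\varphi^\eps w\,\dd x$. As $\eps\to0$ we have $\varphi^\eps\to\varphi$ in $L^2$, and the mean ergodic theorem gives $W^\tau=\int\varphi\,(w-\EE w)\,\dd x$ for $\varphi$. In other words,
$$
\EE[\ell(h_T)\,|\,h_0]=\ell(h_0)+W^\tau(u_0)+\text{const}.
$$
Hence $W^\tau$ is convex, and it is clearly invariant under translations in $y$.

For any choice of signs, $\ell+\sum_\sigma\pm f^\sigma$ is an increasing function of $h$, because the gradients of the $f^\sigma$ have disjoint supports in $y$. So $\ell+W^\tau+\sum_\sigma\pm(F^\tau)^\sigma$ is increasing. This is the first bound in~\eqref{eq:dom}. Finally, if $|h_0-h_0'|\le c(y)$ then $|h_T-h_T'|\le e^{-\tau N_TB}c$. This gives the second bound, with $B$ replaced by $\tau^{-1}(1-e^{-\tau B})$ in the definition of $q$.
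\end{proof}

\begin{lemma}
\label{lem:hu}
Let $M$ be finite and $\sigma\in Y_m$, and let $\pi$ be the translation by $\sigma$ acting on functions of $\zeta$. If $A,A'\in\cH^1$ are convex and invariant under $\sigma$, then
$$
\la DA',(1-\pi)DA\ra\ge0 .
$$
\end{lemma}

\begin{proof}
Every element of $Y$ has order at most two, so $\pi$ is an involution. Split $u=u_++u_-$ according to its eigenvalues $\pm1$. The functions $A$ and $A'$ are even in $u_-$, and the quantity in the statement equals $2\la D_-A',D_-A\ra$.

The standard Ornstein--Uhlenbeck semigroup preserves the hypotheses. After applying it for a short time we may assume that $A$ and $A'$ have square integrable Hessians, which are then nonnegative operators. For $s\in[0,1]$ let $\Gamma_s$ be the Mehler operator which multiplies the component of degree $n$ in $u_-$ by $s^n$, and put $c(s)=\la A',\Gamma_sA\ra$. Then $c'(0)=0$ by evenness, and $c'(1)=\la D_-A',D_-A\ra$. Moreover
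$$
c''(s)=\EE\operatorname{tr}\big(D_-^2A'\;\Gamma_sD_-^2A\big)\ge0,
$$
where $D^2_-$ is the Hessian in $u_-$, because $\Gamma_s$ is a Markov operator. So $c'(1)\ge0$.
\end{proof}

The following proposition is the key estimate of the paper.

\begin{proposition}
\label{prop:mono}
In every model, $V$ is nondecreasing in $\delta$ and nonincreasing in the rates, and it does not increase when the lower level $a$ is raised. Let $f,g\in\cC\cap L^2(M)$ be dominated by $(\varphi,k)$ with $k\le m$, and let $F_\delta=\lambda R_\lambda f$ be computed with viscosity $\delta$. Then for $\delta<\delta'$
\begin{equation}
\label{eq:key}
\lambda\,|\la g,F_{\delta'}-F_\delta\ra|\le2^k\big(V(\delta')-V(\delta)\big).
\end{equation}
\end{proposition}

\begin{proof}
By Lemmas~\ref{lem:volume} and~\ref{lem:compare}~iii) we may assume that the model is finite. By the symmetry $u\mapsto-u$, the bounds~\eqref{eq:dom} also hold for $R_\lambda^\dagger$ and $W^\dagger$, and $-W^\dagger$ is convex. From~\eqref{eq:V2},
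$$
V(\delta')-V(\delta)=2^{-m}(\delta'-\delta)\la\varphi+\nabla W'^\dagger,\varphi+\nabla W\ra\ge0 .
$$
By~\eqref{eq:diff}, the left side of~\eqref{eq:key} is $(\delta'-\delta)|\la\nabla G',\nabla F\ra|$. By translation invariance in $y$ and~\eqref{eq:dom},
$$
|\la\nabla G',\nabla F\ra|\le2^{k-m}\sum_{\sigma\in Y_m/Y_k}\la|\nabla G'^\sigma|,|\nabla F^\sigma|\ra\le2^{k-m}\la\varphi+\nabla W'^\dagger,\varphi+\nabla W\ra .
$$
This proves~\eqref{eq:key}.

If the rates are changed from $r$ to $r'\ge r$, then~\eqref{eq:V2} gives
$$
V'-V=2^{-m}\sum_j(r_j'-r_j)\la DW'^\dagger,(1-E_j)DW\ra .
$$
The operator $1-E_j$ is the average of $1-\pi$ over $\sigma\in Y_j$. So each term is nonpositive by Lemma~\ref{lem:hu}, applied to $A=W$ and $A'=-W'^\dagger$. Finally, by Lemma~\ref{lem:compare}~iii), raising $a$ to $a'$ amounts to sending the rates of the levels $j\le a'$ to infinity.
\end{proof}

\section{Estimates uniform in the viscosity}
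\label{sec:est}

Fix $b>4$ and $c\in(0,1]$. Let $\cM$ be the class of finite models with $\delta\le1$ and $c\,b^{-j}\le r_j\le c^{-1}b^{-j}$. The constants in this section depend only on $b$ and $c$. At $\delta=1$ the constant $K$ is bounded on $\cM$. So Proposition~\ref{prop:mono} and~\eqref{eq:V3} give
\begin{equation}
\label{eq:Vunif}
V\le C\|\varphi\|^2\qquad\text{for all }M\in\cM,\ \lambda\ge1,\ 0\le\varphi\in C_c^\infty(\RR).
\end{equation}

\begin{lemma}
\label{lem:compact}
For $M\in\cM$ there is a probability measure $S$ on $\RR$, with $\int x^2S(\dd x)\le C$, which has the following properties. Let $f\in\cC\cap L^2(M)$ be dominated by $(\varphi,k)$ with $k\le m$, and put $F=\lambda R_\lambda f$. Then
\begin{equation}
\label{eq:tail}
\int\EE|D_\zeta F|\,\dd y\le2^k\min\Big\{\int_x^\infty S*\varphi,\ \int_{-\infty}^xS*\varphi\Big\}.
\end{equation}
If $f=u(\psi\otimes\II_{Y_k})$, then
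\begin{equation}
\label{eq:twopt}
\int\EE D_\zeta F\,\dd y=2^k(S*\psi)(x).
\end{equation}
For fixed $f$ and $\lambda$, as $M$ varies in $\cM$, the functions $F$ form a relatively compact subset of $L^2(\mu)$. The fields $DF$ are bounded in $L^2$, and the measures $\EE|D_\zeta F|\,\dd\zeta$ are bounded and tight on $X$.
\end{lemma}

\begin{proof}
The function $p=\varphi+\EE\nabla_\zeta W$ does not depend on $y$. The map $\varphi\mapsto p$ is bounded on $L^2(\RR)$, commutes with translations and preserves positivity. So $p=S*\varphi$ for a finite positive measure $S$. Its mass is one, because $p-\varphi$ is integrable and is the derivative of a function in $L^2(\RR)$. Taking $\varphi=-\psi'$ we see that $\lambda R_\lambda u(\psi\otimes1)$ has first chaos kernel $S*\psi$. This gives~\eqref{eq:twopt} by translation invariance in $y$. With~\eqref{eq:Vlin} it also gives
$$
V=\frac{\lambda}{2\pi}\int|\hat\varphi(\omega)|^2\,\frac{1-\Re\hat S(\omega)}{\omega^2}\,\dd\omega
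$$
when $\varphi$ has mean zero. For general $\varphi\in C_c^\infty$, Fatou's lemma along the functions $\varphi^\eps$ above gives the inequality $\ge$. Apply this to $\eps^{1/2}\varphi(\eps\,\cdot)$ with $\varphi\ge0$, use~\eqref{eq:Vunif} and let $\eps\to0$. We obtain $\int x^2S(\dd x)\le C$.

Each chaos component of $D_\zeta F$ is an $H^1$ function of $x$, and so it vanishes at infinity. By~\eqref{eq:dom}, $\nabla F$ is integrable in $x$. Therefore
$$
D_\zeta F=\int_x^\infty\nabla_{(x',y)}F\,\dd x'=-\int_{-\infty}^x\nabla_{(x',y)}F\,\dd x' .
$$
The first bound in~\eqref{eq:dom} gives $\int\EE|\nabla_\zeta F|\,\dd y\le2^kp(x)$, and~\eqref{eq:tail} follows. The second shows that the supremum and the total variation of $x\mapsto D_\zeta F$ are at most $\|\varphi\|_{L^1}q(y)$. Here $0\le q\le1$ and $\int q\,\dd y=2^k$. For $J\ge k$, the walk generated by $-B$ can leave $Y_J$ only by a jump of level larger than $J$, so
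$$
\int_{Y\setminus Y_J}q\,\dd y\le2^k\sum_{j>J}r_j\le C2^kb^{-J}.
$$
Together with~\eqref{eq:tail} and the second moment of $S$, this shows that the measures $\EE|D_\zeta F|\,\dd\zeta$ are bounded and tight. Since $DF$ is bounded pointwise, the same holds for $\EE|D_\zeta F|^2\dd\zeta$.

Let $\Pi$ be the projection onto the functions supported in $[-J,J]\times Y_J$ which are constant on intervals of length $1/J$ in $x$ and on cosets of $Y_{-J}$ in $y$. We claim that $\|(1-\Pi)DF\|\to0$ as $J\to\infty$, uniformly in $M$. The part outside the window is small by tightness. Averaging in $x$ costs $O(1/J)$ in squared norm, by the bound on the total variation. Averaging in $y$ costs nothing if $-J\le a$, and otherwise
$$
\|(1-E_{-J})DF\|^2\le\cE(F,F)/r_{-J}\le c^{-1}b^{-J}\lambda\|f\|^2 .
$$
This proves the claim. By the Gaussian Poincar\'e inequality, $F$ is uniformly close to $\EE[F\,|\,\Pi u]$. These conditional expectations are bounded in a finite dimensional Gaussian Sobolev space, which embeds compactly in $L^2$.
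\end{proof}

The next identity is the infinitesimal form of Galilean invariance. It shows that the nonlinearity cannot disappear in the limit.

\begin{lemma}
\label{lem:galilei}
Let $M\in\cM$, and let $\psi\in\cD$ be such that $u(\psi)\in L^2(M)$. Then $F=\lambda R_\lambda u(\psi)$ satisfies
\begin{equation}
\label{eq:ward}
\int D_\zeta F\,\dd\zeta=\int\psi\,\dd\zeta-2\lambda R_\lambda^2\,u(\partial_x\psi).
\end{equation}
\end{lemma}

\begin{proof}
In this proof constants may depend on $M$, $\lambda$ and $\psi$. We first show that $\cN F\in\cH^1$. Put $w_n=\min(n+1,J)^2$, test~\eqref{eq:weak} with $\sum_{n\le N}w_nF_n$, and let $N\to\infty$ along a subsequence as in Lemma~\ref{lem:res}. This gives
\begin{align*}
\sum_nw_n\|F_n\|_1^2&\le C+\sum_n(w_{n+1}-w_n)|\cG(F_{n+1},F_n)|\\
&\le C+C\sum_n(n+1)^{-1/4}w_n\big(\|F_n\|_1^2+\|F_{n+1}\|_1^2\big).
\end{align*}
The terms with large $n$ are absorbed by the left side, and we can let $J\to\infty$.

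For $\theta\in C_c^\infty(\RR)$ let $D_\theta=\int\theta(x)D_\zeta\,\dd\zeta$, with adjoint $D_\theta^*$. Then $D_\theta F\in\cH^1$. We test~\eqref{eq:weak} with $D_\theta^*\chi$. We use $B\theta=0$ and the commutation relations
$$
D_\zeta^2D_\theta^*\chi=D_\theta^*D_\zeta^2\chi+2\theta D_\zeta\chi,\qquad\nabla_\zeta D_\theta^*\chi=D_\theta^*\nabla_\zeta\chi-\theta'\chi .
$$
The result is
$$
D_\theta F=R_\lambda\Big[\lambda\int\theta\psi\,\dd\zeta+\delta D_{\theta''}F+2D^*(\theta\nabla F)+\int\theta'D_\zeta^2F\,\dd\zeta\Big],
$$
where $D^*$ is the adjoint of $D$. Take $\theta$ equal to one near the origin, replace it by $\theta(\eps\,\cdot)$ and let $\eps\to0$. Then $\theta'$ and $\theta''$ tend to zero in $L^2(\RR)$. Since $\cN F\in\cH^1$, Lemma~\ref{lem:trace} shows that the bracket converges in $L^2(\mu)$ to $\lambda\int\psi\,\dd\zeta+2D^*\nabla F$. The operator $D^*\nabla$ generates the translations in $x$, so it commutes with $R_\lambda$. It maps $u(\psi)$ to $-u(\partial_x\psi)$. Finally $D_\theta F\to\int D_\zeta F\,\dd\zeta$ in $L^1(\mu)$ by Lemma~\ref{lem:compact}.
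\end{proof}

\begin{remark}
\label{rem:limits}
Suppose that the resolvents of a sequence of models in $\cM$ converge weakly at some $\lambda$. By Lemma~\ref{lem:compact} they converge strongly, the fields $DF$ converge weakly with uniformly small tails in $L^1$, and the measures $S$ converge along a subsequence. So the Markov property, the conclusions of Lemma~\ref{lem:compact} and the identity~\eqref{eq:ward} pass to the limit. By Lemmas~\ref{lem:volume} and~\ref{lem:compare}~iii), they hold in particular for the infinite models which obey the same bounds on $\delta$ and $r$. By a diagonal argument they also hold for limits of such models.
\end{remark}

\section{The inviscid limit}
\label{sec:inviscid}

Let $r^*_j=b^{-j}$ for $j\in\ZZ$. We call $M_\delta=(\delta,-\infty,\infty,r^*)$ the continuum model. Put $\Lambda=b^{1/z}=(b^2/2)^{1/3}$ and define the renormalization map
\begin{equation}
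\label{eq:rg}
(\mathcal Ru)_t(x,y)=(2\Lambda)^{1/2}\,u_{bt}(\Lambda x,2y).
\end{equation}
It preserves $\mu$. It multiplies the nonlinearity by $b(2\Lambda^3)^{-1/2}=1$ and the viscosity by $b\Lambda^{-2}=(4/b)^{1/3}<1$. It lowers the levels by one and replaces $r_j$ by $b\,r_{j+1}$. These statements follow from a change of variables in $\cE$ and $\cG$. In particular $\mathcal R$ sends the solution of $M_\delta$ to that of $M_{(4/b)^{1/3}\delta}$.

\begin{theorem}
\label{th:inviscid}
Let $b>4$. As $\delta\to0$, the semigroup of $M_\delta$ converges strongly in $L^2(\mu)$, locally uniformly in time, to a strongly continuous Markov semigroup $P_t^*$ which preserves $\mu$. The stationary solution of $M_\delta$ converges in finite dimensional distributions to the associated stationary Markov process $u^*$. This process satisfies $\mathcal Ru^*=u^*$ in law, and it is not Gaussian.
\end{theorem}

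\begin{proof}
Write $V(\delta)$ for the value of $V$ in $M_\delta$. It is nonnegative and nondecreasing, so it has a limit $V_0$ as $\delta\to0$. By~\eqref{eq:key}, $\la g,F_\delta\ra$ converges for all $f,g\in\cC$. By Remark~\ref{rem:limits} the resolvents converge strongly, for each $\lambda\ge1$, to operators $R_\lambda^*$. These satisfy the resolvent identity, and $\lambda R_\lambda^*$ is Markov and preserves $\mu$.

Let $R^1_\lambda$ be the resolvent of $M_1$ and let $f\in\cC$. By~\eqref{eq:key} and~\eqref{eq:V3},
$$
\tfrac12\|f-\lambda R_\lambda^*f\|^2\le\la f,f-\lambda R_\lambda^*f\ra\le\la f,f-\lambda R_\lambda^1f\ra+C_f/\lambda ,
$$
and this tends to zero as $\lambda\to\infty$. So $R_\lambda^*$ is the resolvent of a strongly continuous Markov semigroup. The Trotter--Kato theorem gives the convergence of the semigroups. For bounded $f_i$, the expectation of $\prod_if_i(u_{t_i})$ is obtained by alternately multiplying and applying the semigroup, so it converges too. The invariance under $\mathcal R$ follows from the action of $\mathcal R$ on $M_\delta$.

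Let $0\ne\psi\in\cD$ and $F^*=\lambda R_\lambda^*u(\psi)$. By Remark~\ref{rem:limits}, the identity~\eqref{eq:ward} holds for $F^*$ and $R_\lambda^*$. The operator $R^*_\lambda$ is injective and maps constants to constants, so the right side of~\eqref{eq:ward} is not constant. Hence $DF^*$ is not deterministic, that is
\begin{equation}
\label{eq:nonlinear}
F^*_n\ne0\quad\text{for some }n\ge2 .
\end{equation}
If $u^*$ were Gaussian, the conditional expectations $P_t^*u(\psi)$ would lie in the first chaos, and so would $F^*$.
\end{proof}

\section{Universality}
\label{sec:array}

We come to the main result. Since the lanes of~\eqref{eq:array} are the cosets of $Y_0$, its solution is a field on $X$ and the map~\eqref{eq:rg} applies to it.

\begin{theorem}
\label{th:array}
Let $b>4$ and $\delta>0$, and let $r_j>0$ satisfy $b^jr_j\to1$. Let $u$ be the stationary solution of~\eqref{eq:array}. As $n\to\infty$, the process
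$$
(\mathcal R^nu)_t(x,y)=(2b^{1/z})^{n/2}\,u_{b^nt}(b^{n/z}x,2^ny),\qquad z=\frac6{5-d},
$$
converges in finite dimensional distributions to the process $u^*$ of Theorem~\ref{th:inviscid}. Its transition operators converge to $P_t^*$ strongly in $L^2(\mu)$, locally uniformly in time.
\end{theorem}

The process $\mathcal R^nu$ solves the model with levels $a=-n$ and $m=\infty$, and with
$$
\delta_n=(4/b)^{n/3}\delta,\qquad r_j^{(n)}=b^nr_{j+n}.
$$
The viscosity and the mesh vanish together. In fact, the error in Lemma~\ref{lem:compare}~iii) caused by passing from the continuum to this lattice stays of order one. The following lemma removes it. We fix $\lambda$ and $\varphi\ge0$, and we write $V(\delta,a,r)$ for the value of $V$ in the model $(\delta,a,\infty,r)$.

\begin{lemma}
\label{lem:mesh}
Let $j_0\ge0$ and $a_n=j_0-n$. Then $V(\delta_n,a_n,r^*)\to V_0$.
\end{lemma}

\begin{proof}
Let $r^{n,\kappa}$ be obtained from $r^*$ by multiplying the rates of the levels $j\le a_n$ by $\kappa$, and put
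$$
v_n(\kappa)=V(\delta_n,-\infty,r^{n,\kappa}).
$$
For $\kappa>0$ and viscosity $\delta'$, raising the lower level to $a_n$ gives the model $(\delta',a_n,\infty,r^*)$, whatever the value of $\kappa$. The error in Lemma~\ref{lem:compare}~iii) satisfies
\begin{equation}
\label{eq:epsn}
\eps^2\le C\,\kappa^{-1/2}\,\delta'^{-3/2}\,(b/4)^{a_n/2}.
\end{equation}

Let first $\kappa\in[1/2,1]$ and fix $\delta'>0$. By Proposition~\ref{prop:mono}, for large $n$,
$$
V_0\le V(\delta_n,-\infty,r^*)\le v_n(\kappa)\le V(\delta',-\infty,r^{n,\kappa}).
$$
The bound~\eqref{eq:epsn} tends to zero, so the last term converges to $V(\delta')$. Letting $\delta'\to0$ we obtain $v_n(\kappa)\to V_0$ on $[1/2,1]$.

By Lemma~\ref{lem:compare}~ii), the functions $v_n$ are holomorphic in $\{\Re\kappa>0\}$ and have nonnegative real part. They are bounded at $\kappa=1$, so they form a normal family. By Vitali's theorem, $v_n(\kappa)\to V_0$ for every $\kappa>0$.

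Now take $\delta'=\delta_n$ in~\eqref{eq:epsn}. Since $\delta_n^{-3/2}=\delta^{-3/2}(b/4)^{n/2}$, we get $\eps^2\le C\kappa^{-1/2}$ with $C$ independent of $n$. The numbers $V(\delta_n,a_n,r^*)$ are bounded, by Proposition~\ref{prop:mono}. Therefore
$$
\limsup_n\Big|\sqrt{V(\delta_n,a_n,r^*)}-\sqrt{V_0}\Big|\le C\kappa^{-1/4},
$$
and we let $\kappa\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:array}]
Let $\eta>0$, and choose $j_0$ such that $(1+\eta)^{-1}\le b^jr_j\le1+\eta$ for $j>j_0$. By Proposition~\ref{prop:mono} and Lemma~\ref{lem:compare}~i),
$$
V(\delta_n,-n,r^{(n)})\ge V(\delta_n,a_n,r^{(n)})\ge(1+\eta)^{-2}V(\delta_n,a_n,r^*).
$$
Since $\eta$ is arbitrary, Lemma~\ref{lem:mesh} gives
\begin{equation}
\label{eq:liminf}
\liminf_nV(\delta_n,-n,r^{(n)})\ge V_0 .
\end{equation}

Let $f,g\in\cC$ be dominated by $(\varphi,k)$. Let $F^{(n)}_{\delta'}=\lambda R_\lambda f$ be computed in the model $(\delta',-n,\infty,r^{(n)})$. For fixed $\delta'$ we claim that
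\begin{equation}
\label{eq:fixed}
F^{(n)}_{\delta'}\to F_{\delta'},\qquad V(\delta',-n,r^{(n)})\to V(\delta').
\end{equation}
Indeed $r_j^{(n)}\ge c\,b^{-j}$ for some $c>0$. So by Lemma~\ref{lem:compare}~iii), raising the lower level to a fixed $a$, in these models and in $M_{\delta'}$, costs an error which vanishes as $a\to-\infty$, uniformly in $n$. On the levels $j>a$ we have $r_j^{(n)}/r_j^*\to1$ uniformly, and Lemma~\ref{lem:compare}~i) applies.

Combining~\eqref{eq:key}, \eqref{eq:liminf} and~\eqref{eq:fixed} we obtain
$$
\limsup_n\lambda\,|\la g,F^{(n)}_{\delta_n}-F_{\delta'}\ra|\le2^k\big(V(\delta')-V_0\big).
$$
As $\delta'\to0$ the right side vanishes and $F_{\delta'}\to\lambda R_\lambda^*f$. So the resolvents of $\mathcal R^nu$ converge weakly to $R_\lambda^*$, and by Remark~\ref{rem:limits} they converge strongly. The conditional expectations given $E_{-n}u$ converge strongly to the identity, so the Trotter--Kato theorem applies. We conclude as in Theorem~\ref{th:inviscid}.
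\end{proof}

\section{The bulk diffusivity}
\label{sec:diff}

We finally measure the spreading of correlations along the drive for the unscaled system.

\begin{theorem}
\label{th:diff}
Under the assumptions of Theorem~\ref{th:array}, for all small $\lambda>0$ there is a probability measure $S_\lambda$ on $\RR$ such that
$$
\sum_i\int_0^\infty\lambda e^{-\lambda t}\,\EE\big[u^0_t(\psi)\,u^i_0(\psi')\big]\,\dd t=\la\psi',S_\lambda*\psi\ra,\qquad\psi,\psi'\in C_c^\infty(\RR).
$$
There is $C<\infty$ such that, for these $\lambda$, the bulk diffusivity $\mathsf D(\lambda)=\frac\lambda2\int x^2S_\lambda(\dd x)$ satisfies
$$
C^{-1}\lambda^{-(2-d)/3}\le\mathsf D(\lambda)\le C\lambda^{-(2-d)/3}.
$$
\end{theorem}

\begin{proof}
Write the Laplace variable as $b^{-n}\lambda$ with $\lambda\in[1,b]$. Let $S^{(n)}$ be the measure given by Lemma~\ref{lem:compact} and Remark~\ref{rem:limits} for $\mathcal R^nu$ at $\lambda$. By~\eqref{eq:twopt} and translation invariance in $y$, its image under $x\mapsto b^{n/z}x$ is the required measure $S_{b^{-n}\lambda}$. Since $2/z-1=(2-d)/3$, we must show that the second moment of $S^{(n)}$ is bounded above and below, uniformly in $\lambda\in[1,b]$ and in large $n$. The upper bound is part of Lemma~\ref{lem:compact}.

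Suppose that the lower bound fails. Then along a subsequence $\lambda_n\to\lambda$, and $S^{(n)}$ converges to the Dirac mass at the origin. For $\psi\in C_c^\infty(\RR)$ put $F^*_\psi=\lambda R^*_\lambda u(\psi\otimes\II_{Y_0})$. If $\psi$ is supported in an open interval $I$, we can choose $\varphi\ge|\psi'|$ supported in $I$. By Theorem~\ref{th:array} and~\eqref{eq:tail}, $D_\zeta F^*_\psi$ then vanishes for $x\notin I$. So all chaos kernels of $F^*_\psi$ are supported in powers of $I\times Y$.

The map $\psi\mapsto F_\psi^*$ is linear. By a partition of unity, for every $\psi$ and every $\eps>0$, the kernels of $F^*_\psi$ of degree at least two are supported in $\{|x_1-x_2|\le\eps\}$. Hence they vanish, which contradicts~\eqref{eq:nonlinear}.
\end{proof}

\begin{remark}
The hierarchical structure enters in an essential way in Lemma~\ref{lem:hu}, which needs transverse jumps that are involutive symmetries, and in Lemma~\ref{lem:compare}~iii). It is also the reason why $u^*$ is self-similar only under a discrete group. We have not treated other transverse geometries, non-stationary initial conditions or convergence in path space, and we do not know an explicit formula for the law of $u^*$.
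\end{remark}

\end{document}
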